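# RELAXATION AND HOMOGENIZATION OF VARIATIONAL PROBLEMS ON SMOOTH MANIFOLD VALUED MAPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the $\Gamma$-limit of periodic integral functionals restricted to smooth maps into a compact manifold, when the growth exponent $p\ge2$ is an integer smaller than the dimension of the domain. The limit is the tangentially homogenized energy of Babadjian & Millot, plus the cost of a minimal connection of the singularities with multiplicities in the $p$-th homotopy group. For the $p$-energy, this extends the Bethuel–Brezis–Coron formula to all dimensions and all simply connected targets. It also characterizes the weak limits of sequences of smooth maps.

## 1. Introduction

In ordered media such as liquid crystals or ferromagnets, the state is a map with values in a manifold, and states of finite energy may carry topological defects. Smoothing out a defect costs energy, so smooth almost minimizers are governed by a relaxed functional. For maps from $\Omega\subset\mathbb R^N$ into a compact manifold $\mathcal M$, the model is
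$$\overline E_p(u):=\inf\Big\{\liminf_{n\to\infty}\int_\Omega|\nabla u_n|^p\,dx:\ u_n\in C^\infty(\overline\Omega;\mathcal M),\ u_n\to u\text{ in }L^p\Big\}.$$
For $p=2$, $N=3$ and $\mathcal M=\mathbb S^2$, Bethuel, Brezis & Coron [BBC] proved that $\overline E_2(u)=\int|\nabla u|^2+8\pi L(u)$. Here $L(u)$ is the length of a minimal connection of the singularities in the sense of [BCL]. Cartesian currents gave similar formulas for other sphere valued problems [GMS], and measurable weights were treated in [Mi]. Giaquinta & Mucci [GM] reached all dimensions for $p=2$, under homological assumptions on the target.

Much less is known for general targets. If $p$ is not an integer, weak limits of smooth maps are strong limits [B1, HL]. For integer $p$, the relaxed energy is finite on $W^{1,p}$ when $\mathcal M$ is $(p-1)$-connected [Ha, PR], and [PR] describes the singularities by chains with coefficients in $\pi_p(\mathcal M)$. In dimension $N=p+1$, Hardt & Rivière [HR1, HR2] showed that Hopf singularities, and singularities of rational homotopy type, are joined by rectifiable sets along which smooth sequences form bubbles. Bethuel [B2] then found a map from $B^4$ into $\mathbb S^2$ with infinite relaxed $3$-energy. Further obstructions are given in [DVS], and point singularities of general maps are studied in [CO]. To our knowledge, two questions have remained open for general targets: which maps have finite relaxed energy, and what is its value?

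We answer both, for a class of oscillating energies. Our starting point is the work of Babadjian & Millot [BM], who homogenized such energies on the whole of $W^{1,p}(\Omega;\mathcal M)$ and left the smooth problem aside.

Throughout, $2\le p<N$ are integers, $k:=N-p$, and $\Omega\subset\mathbb R^N$ is bounded, open and convex. The target $\mathcal M\subset\mathbb R^d$ is a compact connected smooth submanifold without boundary. We assume that $\pi_1(\mathcal M)$ acts trivially on $G:=\pi_p(\mathcal M)$, as happens when $\mathcal M$ is simply connected. The integrand $f:\mathbb R^N\times\mathbb R^{d\times N}\to[0,\infty)$ satisfies, for some positive constants $\alpha,\beta,\beta'$:

- $(H_1)$ $f(\cdot,\xi)$ is measurable and $\mathbb Z^N$-periodic;
- $(H_2)$ $f(y,\cdot)$ is positively $p$-homogeneous, and $\alpha|\xi|^p\le f(y,\xi)\le\beta|\xi|^p$;
- $(H_3)$ $|f(y,\xi)-f(y,\xi')|\le\beta'(|\xi|+|\xi'|)^{p-1}|\xi-\xi'|$.

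We define on $L^p(\Omega;\mathbb R^d)$
$$\mathcal F_\varepsilon(u):=\begin{cases}\displaystyle\int_\Omega f\Big(\frac x\varepsilon,\nabla u\Big)dx&\text{if }u\in C^\infty(\overline\Omega;\mathcal M),\\ +\infty&\text{otherwise.}\end{cases}$$
If $C^\infty$ is replaced by $W^{1,p}$, then [BM, Theorem 1.1] states that on every bounded open set the $\Gamma$-limit is $\int Tf_{\rm hom}(u,\nabla u)\,dx$, where
$$Tf_{\rm hom}(s,\xi)=\lim_{t\to\infty}\inf\Big\{t^{-N}\!\int_{(0,t)^N}f(y,\xi+\nabla\varphi)\,dy:\ \varphi\in W^{1,\infty}_0\big((0,t)^N;T_s\mathcal M\big)\Big\}.\tag{1.1}$$

To describe the additional term, we need some definitions. A map $w$ of class $W^{1,p}$ from an oriented $p$-sphere into $\mathcal M$ has a homotopy class $[w]\in G$ (see Section 2). We set
$$\|g\|:=\inf\Big\{\int_{\mathbb S^p}|\nabla w|^p:\ w\in{\rm Lip}(\mathbb S^p;\mathcal M),\ [w]=g\Big\}.$$
A *chain* $T=(\Sigma,\tau,\theta)$ consists of a countably $\mathcal H^k$-rectifiable Borel set, a Borel orientation and a Borel multiplicity $\theta:\Sigma\to G$. We identify $(\tau,\theta)$ with $(-\tau,-\theta)$, and we always require the mass $\mathbf M(T):=\int_\Sigma\|\theta\|\,d\mathcal H^k$ to be finite.

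*Rectangles* and *boxes* are closed oriented parallelepipeds, of dimension $p$ and $p+1$ respectively, with edges parallel to the axes. They are parametrized by the coordinates of their vertices, which gives a meaning to "almost every". For a.e. rectangle $\sigma$ we set $T\cdot\sigma:=\sum_{x\in\Sigma\cap\sigma}\pm\theta(x)$, the sign being that of $\tau(x)\wedge\sigma$. We call $T$ a *connection* of $u\in W^{1,p}(\Omega;\mathcal M)$ if
$$[u|_{\partial B}]=T\cdot\partial B\quad\text{for a.e. box }B\subset\Omega.\tag{1.2}$$

Let $\mathcal R(U)$ be the set of maps $v:U\to\mathcal M$ with $\nabla v\in L^p(U)$ that are locally Lipschitz outside a finite $(k-1)$-dimensional polyhedron. Let $g\in G$, and let $\tau$ orient a $k$-plane $V_\tau$. A map $v\in\mathcal R(\mathbb R^N)$ is *$(t,\kappa)$-admissible* if there is an open unit cube $Q$, centered at $0$ and with $k$ edges parallel to $V_\tau$, such that:

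- $v$ is constant outside a compact subset of $tQ$;
- $v$ has a connection $R-g[V_\tau\cap tQ]$, with $R$ polyhedral and $\mathbf M(R)\le\kappa t^k$.

We define
$$\psi_\kappa(g,\tau):=\liminf_{t\to\infty}\ \inf\Big\{t^{-k}\!\int_{\mathbb R^N}f(y,\nabla v)\,dy:\ v\text{ is $(t,\kappa)$-admissible}\Big\},\qquad\psi_{\rm hom}:=\sup_{\kappa>0}\psi_\kappa,$$
and $\Psi(T):=\int_\Sigma\psi_{\rm hom}(\theta,\tau)\,d\mathcal H^k$.

**Theorem 1.1.** *Under the above assumptions, $\{\mathcal F_\varepsilon\}$ $\Gamma$-converges for the strong $L^p$-topology to*
$$\mathcal F(u):=\int_\Omega Tf_{\rm hom}(u,\nabla u)\,dx+\min\big\{\Psi(T):\ T\text{ is a connection of }u\big\},$$
*where $\mathcal F(u)=+\infty$ if $u\notin W^{1,p}(\Omega;\mathcal M)$ or if $u$ has no connection.*

For $f=|\xi|^p$ both densities are explicit.

**Theorem 1.2.** *A map $u\in W^{1,p}(\Omega;\mathcal M)$ is the weak limit of a sequence in $C^\infty(\overline\Omega;\mathcal M)$ if and only if it has a connection. In that case*
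$$\overline E_p(u)=\int_\Omega|\nabla u|^p\,dx+\min\big\{\mathbf M(T):\ T\text{ is a connection of }u\big\}.$$

For $p=2$ and $\mathcal M=\mathbb S^2$ one has $\|g\|=8\pi|g|$, and we recover [BBC]. For $p=3$ and $\mathcal M=\mathbb S^2$, $\|g\|$ is comparable to $|g|^{3/4}$ [R]. Thus in dimension four the gap $\overline E_3(u)-\int|\nabla u|^3$ is exactly a branched transport cost, for every $u$.

Theorem 1.2 also determines $\overline E_p$ when $\pi_1(\mathcal M)$ is finite. Indeed, smooth maps lift to the compact universal cover, so $\overline E_p(u)$ is the least relaxed energy of a lift of $u$. We do not treat other nontrivial actions of $\pi_1$, nor domains with topology.

The idea we take from [BM] is to freeze the value of the map and to project onto $\mathcal M$ a corrector with values in the tangent space. Such correctors are uniformly small and therefore change no homotopy class, which decouples the bulk energy from the defects. We then freeze the map at points of the concentration set as well, using the blow-up method of [FM].

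Grids and obstruction cochains are used as in [B1, HL], and our gluing is in the spirit of [L]. Following bubbles on slices, and proving rectifiability with a maximal function, are ideas of [HR1, HR2] that go back to [AK].

Section 2 collects topological facts and the properties of the two densities. Section 3 contains the approximation results. The upper bound is proved in Section 4. In Section 5 we prove the lower bound and conclude.

### Notations

We fix $r_0>0$ so that the nearest point projection $\Pi$ onto $\mathcal M$ is smooth up to distance $2r_0$. The chain carried by an oriented set $A$ with multiplicity $g$ is $g[A]$, and a finite sum of such chains over convex polytopes is *polyhedral*. We write $T\sim T'$ if $T\cdot\partial B=T'\cdot\partial B$ for a.e. box. This holds when $T-T'$ is a sum of multiples of boundaries of Lipschitz $(k+1)$-chains. Cut-off functions take values in $[0,1]$, and $C$ denotes constants that may change from line to line.

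## 2. Properties of the energy densities

We use the following known facts.

**(a)** On a Lipschitz $p$-sphere, Lipschitz maps are dense in $W^{1,p}(\cdot\,;\mathcal M)$, and $w\mapsto[w]$ extends to a locally constant function on this space [SU, BN].

**(b)** There is $c_0>0$ such that $\|g\|\ge c_0$ for $g\neq0$, and each set $\{g:\|g\|\le\lambda\}$ is finite [DK, VS].

**(c)** Maps that are smooth outside a finite union of compact smooth $(k-1)$-cells are dense in $W^{1,p}(\Omega;\mathcal M)$ [B1, HL].

**(d)** If $X\subset\mathbb R^N$ is compact and $\mathcal H^k(X)<\infty$, there are cut-off functions $\zeta$ equal to $1$ near $X$, supported arbitrarily close to $X$, with $\|\nabla\zeta\|_{L^p}$ arbitrarily small [EG, Section 4.7].

The $p$-energy is conformally invariant on $\mathbb R^p$, where points have zero $p$-capacity. Hence $\|g\|$ is also the infimum of $\int_{\mathbb R^p}|\nabla w|^p$ over Lipschitz maps of class $g$ that equal a prescribed constant outside a prescribed ball. In particular $\|\cdot\|$ is even and subadditive. Moreover
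$$\big\|[w]\big\|\le C\int_{\partial B}|\nabla w|^p\qquad\text{for }w\in W^{1,p}(\partial B;\mathcal M),\tag{2.1}$$
where $C$ depends only on the ratios of the sides of the box $B$.

*Generic sets.* Given $u\in W^{1,p}(\Omega;\mathcal M)$, choose $v_j$ as in (c), with singular sets $S_j$ and $\|v_j-u\|_{W^{1,p}}^p\le4^{-j}$. For small enough $a_j>0$, the Borel function
$$\Theta:=|\nabla u|^p+\sum_j\Big(2^j|v_j-u|^p+2^j|\nabla v_j-\nabla u|^p+a_j\,{\rm dist}(\cdot,S_j)^{-p}\Big)$$
belongs to $L^1(\Omega)$. A rectangle or a box is *generic* if $\Theta$ is integrable on $\Omega\cap H$ whenever $H$ is the affine hull of one of its faces of dimension $p$ or $p-1$. Almost every translate of a given rectangle or box is generic.

On these faces the $v_j$ are smooth and converge to $u$ in $W^{1,p}$, hence uniformly on the faces of dimension $p-1$. Thus $[u|_{\partial B}]$ is defined for generic $B$, and the identities below extend from continuous maps to $u$.

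*Difference classes.* Let $v,w$ be maps on a rectangle $\sigma$ with $|v-w|<r_0$ on $\partial\sigma$. Consider the map on $\partial([0,1]\times\sigma)$ equal to $v$ on $\{1\}\times\sigma$, to $w$ on $\{0\}\times\sigma$, and to $\Pi((1-r)w+rv)$ on $[0,1]\times\partial\sigma$. Its class is denoted by $\mathrm D(v,w;\sigma)$. This is the difference cochain of obstruction theory [Wh, Chapter V]. It is additive under subdivision of $\sigma$, and
$$\mathrm D(v,w;\sigma)=\mathrm D(v,v';\sigma)+\mathrm D(v',w;\sigma),\qquad\sum_{\sigma\subset\partial B}\mathrm D(v,w;\sigma)=[v|_{\partial B}]-[w|_{\partial B}],\tag{2.2}$$
whenever all the terms are defined. Likewise, $[v|_{\partial B}]$ is additive under subdivision of $B$. If the sides of $\sigma$ have ratios at most $4$, then replacing $[0,1]$ by $[0,h]$ gives, for $0<h\le{\rm diam}\,\sigma$,
$$\|\mathrm D(v,w;\sigma)\|\le C\int_\sigma\big(|\nabla v|^p+|\nabla w|^p\big)+C\int_{\partial\sigma}\Big(h|\nabla v|^p+h|\nabla w|^p+h^{1-p}|v-w|^p\Big).\tag{2.3}$$

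**Remark 2.1.** Let $v\in\mathcal R$ and let $T$ be polyhedral. Take a $(k-1)$-dimensional polyhedron containing $\partial T$ and the singular set of $v$. Both sides of (1.2) are sums over the points where $B$ crosses this polyhedron, and the contribution of a point depends only on the oriented cell that contains it. It therefore suffices to check (1.2) on one transversal box for each cell. The identity then holds for every convex $(p+1)$-dimensional polytope in general position. It also follows that connections add when two such maps are glued with disjoint supports on a common constant background.

**Proposition 2.2.**

*(i) $Tf_{\rm hom}$ is continuous and $p$-homogeneous in $\xi$, and $\alpha|\xi|^p\le Tf_{\rm hom}(s,\xi)\le\beta|\xi|^p$.*

*(ii) $\alpha\|g\|\le\psi_{\rm hom}(g,\tau)\le\beta\|g\|$.*

*(iii) $\psi_{\rm hom}(g,\cdot)$ is lower semicontinuous.*

*Proof.* (i) Homogeneity and the bounds follow from (1.1) and Jensen's inequality. Let $\mathbf P_s$ be the orthogonal projection onto $[T_s\mathcal M]^N$. By [BM, Proposition 2.1], $Tf_{\rm hom}(s,\cdot)$ is the restriction of the usual homogenized density of
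$$\bar f(y,s,\xi)=f(y,\mathbf P_s\xi)+|\xi-\mathbf P_s\xi|^p.$$
This density is quasiconvex, hence locally Lipschitz in $\xi$. By $(H_2)$ and $(H_3)$, we have $\bar f(y,s,\xi)\le(1+C|s-s'|)\bar f(y,s',\xi)$, and this inequality survives homogenization. Continuity follows.

(ii) Write $x=(x',x'')\in V_\tau^\perp\times V_\tau$. Let $w:V_\tau^\perp\to\mathcal M$ be Lipschitz, constant outside the unit ball, and of class $\pm g$. With $A:=V_\tau\cap(1-\kappa)tQ$ and $\lambda>0$ small, set
$$v(x):=w\Big(\frac{x'}{\lambda\,{\rm dist}(x'',\partial A)}\Big)\quad\text{for }x''\in A,\tag{2.4}$$
and extend $v$ by the constant. For the right choice of sign, $-g[A]$ is a connection of $v$, so $v$ is $(t,k\kappa\|g\|)$-admissible. Since $\int|\nabla v|^p\le(1+\lambda^2)^{p/2}t^k\int|\nabla w|^p$, we get the upper bound.

Conversely, let $v$ be $(t,\kappa)$-admissible. The projection of $R$ on $V_\tau$ has measure at most $\kappa t^k/c_0$. For a.e. $x''\in V_\tau\cap tQ$ outside this projection, apply Remark 2.1 to a very large parallelepiped having one face in $V_\tau^\perp\times\{x''\}$. It shows that $v(\cdot,x'')$ has class $\pm g$. Hence $\int|\nabla v|^p\ge(1-\kappa/c_0)t^k\|g\|$.

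(iii) If $\tau'$ is close enough to $\tau$, a cube $Q'$ adapted to $\tau'$ lies in $(1+\kappa)Q$ for some cube $Q$ adapted to $\tau$. The sections $V_{\tau'}\cap Q'$ and $V_\tau\cap(1+\kappa)Q$ are then equivalent up to a polyhedral chain of measure at most $C\kappa$. Therefore $\psi_{C(1+\|g\|)\kappa}(g,\tau)\le\psi_\kappa(g,\tau')\le\psi_{\rm hom}(g,\tau')$. Let $\tau'\to\tau$ and then $\kappa\to0$. ∎

The next example shows that homogenizing first and relaxing over smooth maps afterwards gives a wrong answer.

**Example 2.3.** Let $p=2$ and $f=a(y_1)|\xi|^2$, with $a$ continuous, positive, periodic and not constant. The classical laminate formula gives
$$Tf_{\rm hom}(s,\xi)=\underline a\,|\xi_1|^2+\overline a\sum_{i\ge2}|\xi_i|^2,$$
where $\underline a$ and $\overline a$ are the harmonic and arithmetic means of $a$. Let $V_\tau\perp e_1$. Translate (2.4) to a hyperplane on which $a$ is minimal, and let $\lambda\to0$. Together with (ii), this gives $\psi_{\rm hom}(g,\tau)=(\min a)\|g\|$. On the other hand, (ii) shows that the concentrated density of the integrand $Tf_{\rm hom}$ is at least $\underline a\|g\|$.

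## 3. Discretization

A *random grid of mesh $\delta$* is a rectangular grid of $\mathbb R^N$ whose $N$ side lengths are chosen uniformly in $[\delta,2\delta]$, and whose origin is then chosen uniformly in a cell. We denote the mean by $\mathbb E$, the $i$-skeleton by $K^i$, and we set $K:=K^p$. Almost surely, the rectangles and boxes of the grid avoid any prescribed null set of parameters. By Fubini's theorem and the area formula, for Borel $F\ge0$ and chains $T$,
$$\mathbb E\Big[\delta^{N-i}\!\int_{K^i}F\,d\mathcal H^i\Big]\le C\int F\,dx,\qquad\mathbb E\Big[\delta^k\sum_{\sigma\subset K}\|T\cdot\sigma\|\Big]\le C\,\mathbf M(T).\tag{3.1}$$

Let $K^*$ be the $(k-1)$-skeleton of the dual grid. Let $\rho:\mathbb R^N\setminus K^*\to K$ be obtained by projecting radially from the centers of the cells of dimension $N,N-1,\dots,p+1$. The map $\rho$ preserves each cell $Z$ and is locally Lipschitz. Each projection takes place in dimension larger than $p$, so
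$$\int_Z|w\circ\rho|^p\le C\delta^k\!\int_{K\cap Z}|w|^p,\qquad\int_Z|\nabla(w\circ\rho)|^p\le C\delta^k\!\int_{K\cap Z}|\nabla w|^p.\tag{3.2}$$

For a $G$-valued function $\mathsf c$ on the rectangles of the grid, set $\mathsf c^*:=\sum_\sigma\mathsf c(\sigma)[\sigma^*]$. Here $\sigma^*$ is the dual $k$-cell, oriented so that $\mathsf c^*\cdot\sigma=\mathsf c(\sigma)$. Each box of the grid crosses $K^*$ only at its center. Hence Remark 2.1 gives, for Lipschitz $w:K\to\mathcal M$:
$$\text{if }[w|_{\partial B}]=\sum_{\sigma\subset\partial B}\mathsf c(\sigma)\text{ for all boxes of the grid, then }\mathsf c^*\text{ is a connection of }w\circ\rho.\tag{3.3}$$

When $\mathsf c(\sigma)=P\cdot\sigma$ we write $\mathsf c^*=P^*$. For an oriented $k$-cube $A$, the deformation theorem ([F, 4.2.9], [W]) gives
$$(g[A])^*\sim g[A]+R,\qquad\mathbb E\,\mathbf M(R)\le C\delta\|g\|\,\mathcal H^{k-1}(\partial A).\tag{3.4}$$
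The chain $R$ is swept out by $\partial A$ under successive central projections, so it is polyhedral.

**Lemma 3.1.** *Let $T$ be a chain in an open set $U$, and let $\eta>0$. Then $T\sim P+R$, where $P=\sum_jg_j[A_j]$ is a finite sum over disjoint closed $k$-cubes in $U$, $\mathbf M(R)\le\eta$, and $\Psi(P)\le\Psi(T)+\eta$.*

*Proof.* We may assume $\theta\ne0$ on $\Sigma$, so that $\mathcal H^k(\Sigma)<\infty$. For $x\in\Sigma$, let $g=\theta(x)$. Let $Q_r$ be a closed cube of side $r$, centered at $x$, with $k$ edges parallel to $\tau(x)$. For a.e. $x$ there is an oriented $C^1$ manifold $\Gamma$ through $x$ such that, up to errors $o(r^k)$:

- $T-g[\Gamma]$ has no mass in $Q_r$;
- $\mathcal H^k(\Sigma\cap Q_r)=r^k$;
- the part of $T$ in $Q_r$ has cost $\psi_{\rm hom}(g,\tau(x))r^k$.

Now $\Gamma\cap Q_r$ is a graph of height $o(r)$ over the tangent $k$-cube $A$. Hence $[\Gamma\cap Q_r]-[A]$ differs from a boundary by a collar of measure $o(r^k)$.

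Fix $\eta'>0$. By Vitali's theorem, finitely many disjoint cubes, in each of which these errors are below $\eta'r^k$, carry all the mass of $T$ up to $\eta'$. Sum over these cubes and take $\eta'$ small. ∎

The next lemma removes a part of the singularities at a price controlled by the mass of its connection.

**Lemma 3.2.** *Let $U\Subset U'$ be bounded convex open sets. Let $u\in W^{1,p}(U';\mathcal M)$ have a connection $P+R$, where $P=\sum_jg_j[A_j]$ is a finite sum over disjoint closed $k$-cubes in $U$. Let $A_j'$ be a closed $k$-cube in the relative interior of $A_j$, let $s_j\in\mathcal M$, and let $\eta>0$. Then there is $v\in\mathcal R(U)$ such that*
$$\|v-u\|^p_{W^{1,p}(U)}\le C\,\mathbf M(R)+\eta,\qquad v=s_j\ \text{ near }A_j',$$
*and $v$ has a polyhedral connection $P+R'$ with $\mathbf M(R')\le\eta$. If $P=0$, one can take $v\in C^\infty(\overline U;\mathcal M)$. The constant $C$ depends only on $N$, $p$ and $\mathcal M$.*

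*Proof.* **Step 1.** Let $\eta'>0$, and take $\phi\in C_c^\infty(\mathbb R^N;\mathbb R^d)$ with $\|\phi-u\|^p_{W^{1,p}(U')}\le\eta'$. Let $\delta$ be so small that $\phi$ oscillates by less than $r_0$ on each cell. We keep only the cells contained in $U'$.

If $\delta$ is small enough, then (3.1), (3.4) and Chebyshev's inequality give a generic grid, on whose boxes (1.2) holds, with
$$\delta^k\|u-\phi\|^p_{W^{1,p}(K)}\le C\eta',\qquad\delta^k\sum_\sigma\|R\cdot\sigma\|\le C\,\mathbf M(R),\qquad P^*\sim P+R',\quad\mathbf M(R')\le\eta.$$

Approximate $u$ in $W^{1,p}(K)$ by a Lipschitz $\mathcal M$-valued map with the same classes on all boxes. At an arbitrarily small cost, make this map constant on a tiny ball inside each rectangle $\sigma$. Glue into that ball a map of class $-R\cdot\sigma$ with nearly optimal energy. The result is a Lipschitz map $w:K\to\mathcal M$ with $[w|_{\partial B}]=P\cdot\partial B$ for all boxes of the grid, and
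$$\delta^k\|w-\phi\|^p_{L^p(K)}\le C\eta',\qquad\delta^k\|\nabla(w-\phi)\|^p_{L^p(K)}\le C\big(\eta'+\mathbf M(R)\big).$$

Set $\hat v:=\phi+(w-\phi)\circ\rho$. Since $|\hat v-w\circ\rho|<r_0$, the map $v:=\Pi\circ\hat v$ belongs to $\mathcal R(U)$ and is homotopic to $w\circ\rho$ outside $K^*$. By (3.3), $P+R'$ is a connection of $v$. By (3.2),
$$\|\hat v-u\|^p_{L^p(U)}\le C\eta',\qquad\|\nabla\hat v-\nabla u\|^p_{L^p(U)}\le C\big(\eta'+\mathbf M(R)\big).$$
We also have
$$\nabla v-\nabla u=\nabla\Pi(\hat v)(\nabla\hat v-\nabla u)+\big(\nabla\Pi(\hat v)-\nabla\Pi(u)\big)\nabla u.$$
The last term tends to $0$ in $L^p$ as $\eta'\to0$, so the required estimate holds for small $\eta'$.

**Step 2.** Fix disjoint convex neighborhoods $O_j\Subset U$ of the $A_j'$, at positive distance from all the $\partial A_i$. For small $\delta$, we have $P\cdot\partial B=0$ for every box of a cell meeting $O_j$. Hence $w$ extends continuously to the $(p+1)$-skeleton of these cells.

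Let $K_j$ be the $p$-skeleton of the cells meeting $A_j'$. For small $\delta$ it lies in $O_j$, where it is contractible. By cellular approximation, it is also contractible within that $(p+1)$-skeleton. So there is a Lipschitz homotopy $\Xi:K_j\times[0,1]\to\mathcal M$ from $w$ to $s_j$.

Take $\zeta$ as in (d) with $X=A_j'$. On its support, replace $v$ by
$$\Pi\big((1-\zeta)(\phi-\phi\circ\rho)+\Xi(\rho,\zeta)\big).$$
The new map equals $s_j$ near $A_j'$. It is homotopic to $v$ outside $K^*$, so it has the same connections. On the support of $\zeta$, its gradient is bounded by $C(1+|\nabla\rho|+|\nabla\zeta|)$, with $C$ independent of $\zeta$. Since $\nabla\rho\in L^p_{loc}$, the change is arbitrarily small in $W^{1,p}$.

If $P=0$, the same argument shows that $w$ is null-homotopic on the $p$-skeleton of the cells meeting $\overline U$. We use the same formula with $X=K^*\cap\overline U$. The resulting map is Lipschitz near $\overline U$, and it remains to mollify it and to project. ∎

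## 4. The upper bound

**Lemma 4.1.** *If $T$ is a connection of $u\in W^{1,p}(\Omega;\mathcal M)$, then*
$$\Gamma\text{-}\limsup_{\varepsilon\to0}\mathcal F_\varepsilon(u)\le\int_\Omega Tf_{\rm hom}(u,\nabla u)\,dx+\Psi(T).$$

*Proof.* **Step 1.** Assume $0\in\Omega$. For $\lambda>1$, the map $u(\cdot/\lambda)$ is defined on $\lambda\Omega\Supset\Omega$, and it tends to $u$ in $L^p(\Omega)$ as $\lambda\to1$. The dilation multiplies both terms on the right by $\lambda^k$. The $\Gamma$-upper limit is lower semicontinuous. We may therefore assume that $u$ and $T$ are given on a bounded convex set $\Omega''\Supset\Omega$, and compute the right-hand side on $\Omega''$.

Fix $\eta\in(0,1)$. We write $\omega(\eta)$ for quantities independent of $\varepsilon$ that vanish as $\eta\to0$. Let $P=\sum g_j[A_j]$ and $R$ be given by Lemma 3.1, and let $\tau_j$ orient $A_j$. Choose a convex open set $\Omega'\Subset\Omega''$ containing $\overline\Omega$ and all the $A_j$. Choose cubes $A_j'$ and a number $\kappa>0$ such that
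$$\sum_j\|g_j\|\,\mathcal H^k(A_j\setminus A_j')\le\eta,\qquad\kappa\sum_j\mathcal H^k(A_j)\le\eta.$$
For each $j$, take $t_j\ge\|g_j\|/\kappa$ and a $(t_j,\kappa)$-admissible map $w_j$ for $(g_j,\tau_j)$ with
$$\int f(y,\nabla w_j)\,dy\le t_j^k\big(\psi_{\rm hom}(g_j,\tau_j)+\kappa\big).$$
Let $Q_j$ be its cube, and let $s_j$ be its value outside $t_jQ_j$.

Lemma 3.2 provides $v\in\mathcal R(\Omega')$ equal to $s_j$ near $A_j'$, with connection $P+R'$, $\mathbf M(R')\le\eta$, and $\|v-u\|^p_{W^{1,p}(\Omega')}\le C\eta$. By Proposition 2.2 (i),
$$\int_{\Omega'}Tf_{\rm hom}(v,\nabla v)\le\int_{\Omega''}Tf_{\rm hom}(u,\nabla u)+\omega(\eta).$$

**Step 2.** We now add the tangential correctors of [BM]. Let $x_0$ be a Lebesgue point of $\nabla v$ and of $Tf_{\rm hom}(v,\nabla v)$, lying neither in the singular set of $v$ nor in any $A_j'$. Set $s=v(x_0)$ and $\xi=\nabla v(x_0)$.

Choose an integer $t$ and $\varphi\in W_0^{1,\infty}((0,t)^N;T_s\mathcal M)$ whose mean energy in (1.1) is at most $Tf_{\rm hom}(s,\xi)+\eta$. Extend $\varphi$ periodically. Let $Q(x_0,r)$ be the cube of side $r$ centered at $x_0$. On the cells of the lattice $\varepsilon t\mathbb Z^N$ contained in this cube, set
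$$v_\varepsilon:=\Pi\big(v+\varepsilon\varphi(\cdot/\varepsilon)\big),$$
and set $v_\varepsilon:=v$ elsewhere. Since $\nabla\Pi(s)$ is the identity on $T_s\mathcal M$, we have on these cells
$$|\nabla v_\varepsilon-\xi-\nabla\varphi(\cdot/\varepsilon)|\le C\big(|\nabla v-\xi|+r+\varepsilon\big),$$
with $C$ depending on $x_0$ and $\varphi$. By $(H_3)$, for all small $r$,
$$\limsup_{\varepsilon\to0}\int_{Q(x_0,r)}f\Big(\frac x\varepsilon,\nabla v_\varepsilon\Big)\le\int_{Q(x_0,r)}\big(Tf_{\rm hom}(v,\nabla v)+2\eta\big).$$

By Vitali's theorem, finitely many disjoint cubes of this kind cover $\Omega'$ up to a set on which $\beta\int|\nabla v|^p\le\eta$. We may take their closures disjoint from the singular set and from the $A_j'$. Modifying $v$ in each of them, we obtain $v_\varepsilon\in\mathcal R(\Omega')$ with $v_\varepsilon\to v$ uniformly and
$$\limsup_{\varepsilon\to0}\int_{\Omega'}f\Big(\frac x\varepsilon,\nabla v_\varepsilon\Big)\le\int_{\Omega'}Tf_{\rm hom}(v,\nabla v)+C\eta.$$
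These maps equal $s_j$ in a fixed neighborhood of $A_j'$. For small $\varepsilon$ they are homotopic to $v$ outside its singular set, so $P+R'$ is still a connection.

**Step 3.** Tile the plane of $A_j$ with translates of $\varepsilon(t_j+N)(V_{\tau_j}\cap Q_j)$, and keep the tiles contained in $A_j'$. Move the center of each tile to a nearest point $x_c\in\varepsilon\mathbb Z^N$. The cubes $x_c+\varepsilon t_jQ_j$ are disjoint, and for small $\varepsilon$ they lie in the region where $v_\varepsilon=s_j$.

In each of them, replace $v_\varepsilon$ by $w_j((x-x_c)/\varepsilon)$. Call the resulting map $\tilde v_\varepsilon$. Then $\tilde v_\varepsilon\to v$ in $L^p$. By periodicity and homogeneity, the added energy is at most
$$\sum_j\big(\psi_{\rm hom}(g_j,\tau_j)+\kappa\big)\mathcal H^k(A_j)\le\Psi(T)+2\eta.$$

By Remark 2.1, a connection of $\tilde v_\varepsilon$ is obtained by adding to $P+R'$ the connections of the inserted maps. Their flat parts cancel $P$ up to the following errors.

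- Translating them back into the plane of $A_j$ produces collars of total mass at most $C\|g_j\|\mathcal H^k(A_j)/t_j$.
- The part of $A_j$ left uncovered has measure at most $\mathcal H^k(A_j\setminus A_j')+C\mathcal H^k(A_j)/t_j+o(1)$.

The remainders in the definition of admissibility have total mass at most $\kappa\sum_j\mathcal H^k(A_j)$. Hence, for small $\varepsilon$, $\tilde v_\varepsilon$ has a connection of mass at most $C\eta$.

**Step 4.** Apply Lemma 3.2 to $\tilde v_\varepsilon$, with $P=0$, on $\Omega\Subset\Omega'$. We obtain $u_\varepsilon\in C^\infty(\overline\Omega;\mathcal M)$ with $\|u_\varepsilon-\tilde v_\varepsilon\|^p_{W^{1,p}(\Omega)}\le C\eta$. By $(H_3)$ and Hölder's inequality,
$$\limsup_{\varepsilon\to0}\mathcal F_\varepsilon(u_\varepsilon)\le\int_{\Omega''}Tf_{\rm hom}(u,\nabla u)+\Psi(T)+\omega(\eta),\qquad\limsup_{\varepsilon\to0}\|u_\varepsilon-u\|_{L^p(\Omega)}\le\omega(\eta).$$
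A diagonal argument as $\eta\to0$ ends the proof. ∎

## 5. The lower bound

Let $\varepsilon_n\to0$ and $u_n\to u$ in $L^p$, with $\mathcal F_{\varepsilon_n}(u_n)$ converging to a finite limit. Then $u\in W^{1,p}(\Omega;\mathcal M)$, and $e_n:=|\nabla u_n|^p+|\nabla u|^p$ is bounded in $L^1$. Passing to a subsequence, we assume that $\|u_n-u\|^p_{L^p}\le4^{-n}$ and
$$f(\cdot/\varepsilon_n,\nabla u_n)\,\mathcal L^N\overset{*}{\rightharpoonup}\mu\quad\text{in }\Omega.$$
From now on, generic sets are defined after adding $\sum_n(n^{-2}e_n+2^n|u_n-u|^p)$ to $\Theta$.

### 5.1. Existence of a connection

Let $\sigma$ be generic. By the Gagliardo–Nirenberg inequality in dimension $p-1$, $u_n\to u$ uniformly on $\partial\sigma$. Hence $\mathrm D_n(\sigma):=\mathrm D(u,u_n;\sigma)$ is defined for large $n$; we set it equal to $0$ when it is not defined. Since $u_n$ is smooth, (2.2) gives, for generic boxes and large $n$,
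$$\sum_{\sigma\subset\partial B}\mathrm D_n(\sigma)=[u|_{\partial B}].\tag{5.1}$$

Cut $\sigma$ into generic pieces with side ratios at most $4$, and apply (2.3) to each piece with $h=n^{-3}$. The boundary terms tend to zero, and by (b) they can be absorbed. Thus, with $C_1$ independent of the shape of $\sigma$,
$$\|\mathrm D_n(\sigma)\|\le C_1\int_\sigma e_n\,d\mathcal H^p\quad\text{for all large }n.\tag{5.2}$$

**Lemma 5.1.** *There are a subsequence and a connection $T$ of $u$ such that, for a.e. rectangle $\sigma$, $\mathrm D_n(\sigma)=T\cdot\sigma$ for all large $n$.*

*Proof.* **Step 1. Compactness.** Fix a rectangle $\sigma$. In this step, $x$ ranges over the translations that keep the sets involved inside $\Omega$. By (5.2) and Fubini's theorem,
$$\limsup_n\ \mathcal L^N\big(\{x:\|\mathrm D_n(\sigma+x)\|\ge\lambda\}\big)\le C\,\mathcal H^p(\sigma)/\lambda.\tag{5.3}$$
We claim that if $\sigma_h$ is obtained by changing one parameter of $\sigma$ by $h$, then
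$$\lim_{h\to0}\ \limsup_n\ \mathcal L^N\big(\{x:\mathrm D_n(\sigma_h+x)\ne\mathrm D_n(\sigma+x)\}\big)=0.\tag{5.4}$$

If a side of $\sigma$ is moved, $\sigma$ and $\sigma_h$ differ by a rectangle of measure $O(h)$, and we use (5.3) with $\lambda=c_0$.

Otherwise $\sigma$ and $\sigma_h$ are opposite faces of a box $B$ of thickness $h$. The other faces have measure $O(h)$, and (5.3) applies to them. In view of (5.1), it remains to estimate the set where $[u|_{\partial B+x}]\neq0$.

Cut $B$ into $O(h^{-p})$ boxes $B'$ with sides in $[h,2h]$. If $[u|_{\partial B+x}]\ne0$, one of the $B'+x$ has a nonzero class. By (2.1) and (b), there is $c>0$ such that for this box
$$\int_{\partial B'+x}\big(|\nabla u|^p-ch^{-p}\big)_+\ge c.$$
Summing over $B'$ and integrating in $x$, we see that the set in question has measure at most $C\int_\Omega(|\nabla u|^p-ch^{-p})_+$. This tends to $0$ with $h$, and (5.4) follows.

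Integrate (5.4) over the shapes of $\sigma$. By the Riesz–Kolmogorov criterion, for each $g\in G$ the indicator functions of $\{\mathrm D_n=g\}$ are relatively compact in $L^1_{loc}$ of the parameter space. By (5.3) and (b), the values of $\mathrm D_n$ do not escape to infinity. Hence, along a subsequence, $\mathrm D_n(\sigma)$ is eventually equal to some $\mathrm D(\sigma)\in G$ for a.e. $\sigma$.

**Step 2. Slices.** Fix $I\subset\{1,\dots,N\}$ with $p$ elements. Write $x=(y,z)\in\mathbb R^I\times\mathbb R^{I^c}$ and $H_z:=\Omega\cap(\mathbb R^I\times\{z\})$, and give rectangles in $H_z$ the orientation of $\mathbb R^I$. For a.e. $z$, the function $\Theta$ is integrable on $H_z$, $\mathrm D(\sigma)$ exists for a.e. $\sigma\subset H_z$, and
$$\mathfrak e(z):=\liminf_n\int_{H_z}e_n<\infty.$$

Along a subsequence depending on $z$, the measures $e_n\mathcal H^p$ on $H_z$ converge weakly* to a measure of mass at most $\mathfrak e(z)$. It has finitely many atoms of mass at least $c_0/C_1$. A generic rectangle that avoids them can be cut into generic pieces of measure less than $c_0/C_1$. By (5.2), $\mathrm D_n$ eventually vanishes on such a rectangle.

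By additivity, there is a $G$-valued function $\theta_I$ on $H_z$, vanishing away from these atoms, such that
$$\mathrm D(\sigma)=\sum_{x\in\sigma}\theta_I(x)\ \text{ for a.e. }\sigma\subset H_z,\qquad\sum_{x\in H_z}\|\theta_I(x)\|\le C_1\mathfrak e(z).\tag{5.5}$$
By Fatou's lemma, $\mathfrak e$ is integrable. The element $\theta_I(x)$ is the a.e. value of $\mathrm D$ on small rectangles around $x$. Thus $\theta_I$ is a Borel function on $\Omega$, once we set it equal to zero over a null set of $z$.

**Step 3. Rectifiability.** The set $\{\theta_I\neq0\}$ is Borel with finite sections. It is therefore a countable union of graphs $y=\gamma(z)$ of Borel functions defined on Borel sets. We claim that each $\gamma$ has approximate partial derivatives a.e. By [F, 3.1.4 and 3.1.8], its graph is then contained in countably many Lipschitz graphs, except over a null set of $z$.

Fix a line parallel to a coordinate axis of $\mathbb R^{I^c}$, and regard $z$ as a real variable on it. Let $W\subset\Omega$ be the $(p+1)$-dimensional slice above this line. For a.e. line, $\Theta$ is integrable on $W$, (5.5) holds for a.e. $z$, and a subsequence of the measures $e_n\mathcal H^{p+1}$ on $W$ converges weakly* to a finite measure $\nu$.

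Let $r(z)>0$ be the distance from $(\gamma(z),z)$ to the other points of $H_z\cap\{\theta_I\ne0\}$ and to the relative boundary of $H_z$. For a.e. $z$ in the domain of $\gamma$:

- $\Lambda:=\sup_{h>0}h^{-1}\nu(\{(y,z'):|z'-z|\le h\})$ is finite;
- $\gamma$ and $r$ are approximately continuous at $z$;
- $z$ is a Lebesgue point of the map $z'\mapsto|\nabla u(\cdot,z')|^p\in L^1(\mathbb R^I)$, where $\nabla u$ is extended by zero.

Let $z'\to z$ within a set of density one at $z$ along which these three functions converge, and put $h=|z'-z|$. Choose uniformly at random a rectangle $\sigma'\subset\mathbb R^I$ around $\gamma(z)$ whose sides are at distances between $Lh$ and $2Lh$ from $\gamma(z)$. The box $B:=\sigma'\times[z,z']$ is almost surely generic.

By Fatou's lemma, the mean of $\liminf_n\int_{\partial\sigma'\times[z,z']}e_n$ is at most $C\Lambda/L$. Fix $L$ large in terms of $\Lambda$. By (5.2), with probability at least $3/4$, $\mathrm D_n$ vanishes on all the lateral faces of $B$ for infinitely many $n$.

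By the Lebesgue point property, the mean of $\int_{\partial B}|\nabla u|^p$ tends to $0$ as $z'\to z$. By (2.1), whose constant now depends on $L$, we have $[u|_{\partial B}]=0$ with probability at least $3/4$ when $h$ is small.

Choose $\sigma'$ for which both events occur. Then (5.1) and (5.5) give
$$\mathrm D(\sigma'\times\{z'\})=\mathrm D(\sigma'\times\{z\})=\theta_I(\gamma(z),z)\neq0.$$
So $\sigma'\times\{z'\}$ contains a point of $\{\theta_I\ne0\}$. Since $\gamma(z')\to\gamma(z)$ and $r(z')\to r(z)>0$, this point is $(\gamma(z'),z')$. Therefore
$$|\gamma(z')-\gamma(z)|\le CL|z'-z|.$$
By [F, 3.1.8], $\gamma$ is approximately differentiable a.e. along the line, which proves the claim.

**Step 4. The multiplicity.** Discard the exceptional null sets of $z$. Then $\Sigma:=\bigcup_I\{\theta_I\ne0\}$ is countably $\mathcal H^k$-rectifiable. Choose a Borel orientation $\tau$, and let $J_I$ be the Jacobian of the projection from $\Sigma$ to $\mathbb R^{I^c}$. By (5.5) and the area formula,
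$$\int_\Sigma\|\theta_I\|J_I\,d\mathcal H^k<\infty.$$

Cover $\Sigma$, up to a null set, by countably many $C^1$ manifolds. Let $\Gamma$ be one of them. At $\mathcal H^k$-a.e. $x_0\in\Gamma\cap\Sigma$, the Lebesgue–Besicovitch theorem shows that the set where $\theta_I\neq\theta_I(x_0)1_\Gamma$ has zero $k$-dimensional density for the measure $J_I\mathcal H^k$ on $\Sigma\cup\Gamma$. By the area formula, the set of $\sigma$ for which $x_0+r\sigma$ meets this set has locally vanishing measure as $r\to0$. With $V:=V_{\tau(x_0)}$, we deduce that for rectangles parallel to $\mathbb R^I$,
$$\mathrm D(x_0+r\sigma)\to\theta_I(x_0)\,\#(\sigma\cap V)\quad\text{locally in measure as }r\to0.\tag{5.6}$$
We also have, at $\mathcal H^k$-a.e. $x_0$ [EG, Section 2.4],
$$r^{-k}\int_{|x-x_0|<r}|\nabla u|^p\,dx\to0.\tag{5.7}$$
By (2.1), this gives $[u|_{x_0+r\partial B}]\to0$ locally in measure. Hence, by (5.1), the limits in (5.6) sum to zero over the oriented faces of a.e. box.

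When $J_I(x_0)\ne0$, let $\epsilon_I=\pm1$ be the sign of the intersection of $V$ with $\mathbb R^I$. Suppose that $J_I(x_0)$ and $J_{I'}(x_0)$ are both nonzero and that $I\cup I'$ has $p+1$ elements. There is an open set of boxes whose boundary meets $V$ exactly twice, once in a face parallel to $\mathbb R^I$ and once in a face parallel to $\mathbb R^{I'}$. The two intersections have opposite signs, so
$$\epsilon_I\theta_I(x_0)=\epsilon_{I'}\theta_{I'}(x_0).$$

The sets $I$ with $J_I(x_0)\ne0$ index the bases of $\mathbb R^N/V$ made of coordinate vectors. Any two of these bases are linked by exchanges of one vector. Thus $\theta(x_0):=\epsilon_I\theta_I(x_0)$ does not depend on $I$.

Set $T:=(\Sigma,\tau,\theta)$. Its mass is finite, because $\sum_IJ_I\ge1$. The set $\{J_I=0\}$ has null projection, so (5.5) gives $\mathrm D(\sigma)=T\cdot\sigma$ for a.e. $\sigma$. By (5.1), $T$ is a connection of $u$. ∎

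### 5.2. The concentrated energy

**Lemma 5.2.** *For this connection, $\mu(X)\ge\int_X\psi_{\rm hom}(\theta,\tau)\,d\mathcal H^k$ for every Borel set $X\subset\Sigma$.*

*Proof.* **Step 1. Blow-up.** Let $x_0\in\Gamma\cap\Sigma$ satisfy (5.6) and (5.7). Write $g=\theta(x_0)$, $\tau=\tau(x_0)$ and $V=V_\tau$. For a.e. such point,
$$r^{-k}\mu(x_0+r\,\cdot)\overset{*}{\rightharpoonup}m\,\mathcal H^k|_V,$$
where $m<\infty$ is the derivative of $\mu$ with respect to $\mathcal H^k|_\Gamma$ at $x_0$. It suffices to prove that $m\ge\psi_{\rm hom}(g,\tau)$.

By (5.7), there are $r_j\to0$ and $s\in\mathcal M$ such that $u(x_0+r_j\,\cdot)\to s$ in $W^{1,p}_{loc}$. Choose $n_j$ increasing fast enough, so that in particular $t_j:=r_j/\varepsilon_{n_j}\to\infty$. Let $x_j\in\varepsilon_{n_j}\mathbb Z^N$ be a point nearest to $x_0$; then $|x_j-x_0|=o(r_j)$. The smooth maps $v_j(x):=u_{n_j}(x_j+r_jx)$ satisfy
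$$v_j\to s\ \text{ in }L^p_{loc},\qquad f(t_jx,\nabla v_j)\,\mathcal L^N\overset{*}{\rightharpoonup}m\,\mathcal H^k|_V.\tag{5.8}$$
They are bounded in $W^{1,p}_{loc}$, so $\sup_{\partial\sigma}|v_j-s|\to0$ locally in measure.

By (2.3), the difference class between $s$ and the rescaled $u$ tends to $0$ locally in measure. Together with (2.2), (5.6) and Lemma 5.1, this gives
$$\mathrm D(v_j,s;\sigma)\to-g[V]\cdot\sigma\quad\text{locally in measure.}\tag{5.9}$$

**Step 2. Matching the boundary values.** Let $Q$ be a unit cube adapted to $\tau$, let $\kappa$ be small, and set $Q^i:=(1-i\kappa)Q$. Take a random grid of mesh $\delta=c\kappa$. The dimensional constant $c$ is so small that no cell meets two of the sets $\partial Q^0,\dots,\partial Q^7$.

With probability tending to $1$ as $j\to\infty$, every rectangle $\sigma$ of the grid that meets $Q$ satisfies
$$|v_j-s|<r_0/2\ \text{ on }\partial\sigma,\qquad\mathrm D(v_j,s;\sigma)=-g[V]\cdot\sigma.$$
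We work on this event.

Call a rectangle of the grid *inner* if it meets $Q^3$. Let $\chi$ be a cut-off function with $\chi=1$ on $Q^2$, $\chi=0$ outside $Q^1$, and $|\nabla\chi|\le C/\kappa$. Define $w:K\to\mathcal M$ by
$$w:=v_j\ \text{ on inner rectangles},\qquad w:=\Pi(s+\chi\phi_\sigma)\ \text{ on the other rectangles }\sigma.$$
Here $\phi_\sigma$ is the $1$-homogeneous extension of $(v_j-s)|_{\partial\sigma}$ from the center of $\sigma$. The map $w$ is Lipschitz. The cochain $\mathsf c(\sigma):=\mathrm D(w,s;\sigma)$ equals $-g[V]\cdot\sigma$ on inner rectangles and vanishes on the others.

Let $\zeta$ be a cut-off function with $\zeta=0$ on $Q^6$, $\zeta=1$ outside $Q^5$, and $|\nabla\zeta|\le C/\kappa$. Set
$$\tilde v_j(x):=\begin{cases}v_j\big(x+\zeta(x)(\rho(x)-x)\big)&\text{in }Q^4,\\ w(\rho(x))&\text{outside }Q^4.\end{cases}$$
The two formulas agree on $Q^4\setminus Q^5$. Thus $\tilde v_j\in\mathcal R(\mathbb R^N)$. It equals $v_j$ in $Q^6$, and it equals $s$ outside a compact subset of $Q$.

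Deforming $\zeta$ to $1$ shows that $\tilde v_j$ is homotopic to $w\circ\rho$ outside $K^*$. By (2.2) and (3.3), $\mathsf c^*$ is a connection of $\tilde v_j$.

The cochains $\mathsf c$ and $\sigma\mapsto-g[V\cap Q]\cdot\sigma$ differ, by $\pm g$, on at most $C\kappa\delta^{-k}$ rectangles. Combining this with (3.4), we find
$$\mathsf c^*\sim R-g[V\cap Q],\qquad R\text{ polyhedral},\qquad\mathbb E\,\mathbf M(R)\le C\kappa\|g\|.\tag{5.10}$$

**Step 3. The energy in the shell.** We first condition on the side lengths of the grid. Then $\rho(x)=x+b(x-o)$, where $o$ is the origin of the grid and $b$ is periodic. Moreover $|b|\le C\delta$, and by (3.2) the mean of $|\nabla b|^p$ over a cell is at most $C$.

If $c$ is small, then for each fixed $y$ the map $x\mapsto x+\zeta(x)b(y)$ is a diffeomorphism with Jacobian at least $1/2$. Substituting $y=x-o$ and using Fubini's theorem, we get
$$\mathbb E\int_{Q^4\setminus Q^6}|\nabla\tilde v_j|^p\le C\int_{Q\setminus Q^7}|\nabla v_j|^p.$$

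On a rectangle that is not inner,
$$\int_\sigma|\nabla w|^p\le C\delta\int_{\partial\sigma}\big(|\nabla v_j|^p+\delta^{-p}|v_j-s|^p\big),$$
and $w=s$ on it unless it meets $Q^1$. Hence (3.2), and (3.1) with $i=p$ and $i=p-1$, give
$$\mathbb E\int_{Q\setminus Q^4}|\nabla\tilde v_j|^p\le C\int_{Q\setminus Q^7}\big(|\nabla v_j|^p+\delta^{-p}|v_j-s|^p\big).$$
By (5.8) and $(H_2)$, both right-hand sides have upper limit at most $Cm\kappa$.

By Chebyshev's inequality, for large $j$ we can choose a grid in our event for which $\mathbf M(R)\le C\kappa\|g\|$ in (5.10) and
$$\int_Qf(t_jx,\nabla\tilde v_j)\,dx\le m+C(m+1)\kappa.$$
The map $\tilde v_j(\cdot/t_j)$ is then $(t_j,\kappa')$-admissible, with $\kappa':=C(1+\|g\|)\kappa$. Therefore $\psi_{\kappa'}(g,\tau)\le m+C(m+1)\kappa$. Letting $\kappa\to0$ gives $\psi_{\rm hom}(g,\tau)\le m$. ∎

### 5.3. Proof of Theorem 1.1 and Theorem 1.2 completed

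Apply [BM, Theorem 1.1] on open cubes and differentiate. This gives $d\mu/d\mathcal L^N\ge Tf_{\rm hom}(u,\nabla u)$ a.e. in $\Omega$. Since $\mathcal L^N(\Sigma)=0$, Lemmas 5.1 and 5.2 provide a connection $T$ of $u$ with
$$\lim_n\mathcal F_{\varepsilon_n}(u_n)\ge\mu(\Omega)\ge\int_\Omega Tf_{\rm hom}(u,\nabla u)\,dx+\Psi(T).$$
Together with Lemma 4.1, this proves the $\Gamma$-convergence, with an infimum over connections in place of the minimum. Applying the last inequality to a recovery sequence shows that the infimum is attained. This proves Theorem 1.1.

For $f=|\xi|^p$, the functionals $\mathcal F_\varepsilon$ do not depend on $\varepsilon$, and their $\Gamma$-limit is $\overline E_p$. Proposition 2.2 with $\alpha=\beta=1$ gives $Tf_{\rm hom}(s,\xi)=|\xi|^p$ and $\psi_{\rm hom}(g,\tau)=\|g\|$. Finally, $\overline E_p(u)$ is finite exactly when $u$ is the weak $W^{1,p}$ limit of a sequence of smooth maps. This proves Theorem 1.2. ∎
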